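\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddc}{\mathrm{i}\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\title[Criteria for general elliptic Hessian equations]{Nakai-Moishezon type criteria for general elliptic\\ Hessian equations on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We attach a right-Noetherian polynomial to every elliptic condition on the eigenvalues of a real $(1,1)$-form. If a class on a compact K\"ahler manifold satisfies the strict intersection inequalities of this polynomial, then it contains a form satisfying the condition for some metric in the given K\"ahler class. Conversely, if it contains such a form for every metric in that class, then the non-strict inequalities hold. The converse needs one mild hypothesis, which all convex conditions satisfy. Under this hypothesis, the condition is cohomological if and only if it is defined by a right-Noetherian polynomial. We deduce numerical criteria for general concave equations, including the Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions.
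\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\chi)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and let $\alpha$ be a smooth closed real $(1,1)$-form. By Yau's theorem \cite{Yau}, the complex Monge-Amp\`ere equation is solvable in $[\alpha]$ as soon as this class contains a positive form. By the theorem of Demailly and P\u aun \cite{DP}, intersection numbers decide whether it does. The analytic half of this picture extends to the concave operators of Caffarelli, Nirenberg, and Spruck \cite{CNS}. For these, Sz\'ekelyhidi \cite{Sz} proved a priori estimates in the presence of a subsolution, and Guo and Song \cite{GS} characterized solvability analytically. Sz\'ekelyhidi posed the problem of finding geometric conditions that produce subsolutions, and he expected results of Demailly-P\u aun type for a large class of equations.

Such results are now known for the $J$-equation, by Chen \cite{Chen} and Song \cite{Song}, for the supercritical LYZ equation \cite{Chen,CLT}, and for generalized Monge-Amp\`ere equations \cite{DaP,FM1}. Chen, Nie, and Xu \cite{CNX} treated the equations given by the right-Noetherian polynomials of Lin \cite{Lin} on projective manifolds. Fu, Li, Zhang, and Zhang \cite{FLZZ} proved the criterion for these polynomials on all compact K\"ahler manifolds, and Fang and Ma \cite{FM2} completed the corresponding existence theory.

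All these equations are linear combinations of wedge products, so their intersection numbers are found by integrating them. A general equation cannot be integrated in this way, and it is not clear which numbers a criterion should involve. This is already so for the form-type Calabi-Yau equation of Fu, Wang, and Wu \cite{FWW}, solved by Tosatti and Weinkove \cite{TW}. In this paper we find these numbers for an arbitrary elliptic condition on the eigenvalues, and we determine what they detect.

\subsection{General elliptic conditions}

An \emph{elliptic set} is an open symmetric set $K\subset\R^n$ with $\varnothing\ne K\ne\R^n$ and $K+[0,\infty)^n\subset K$; compare \cite{HL}. It need not be convex or smoothly bounded. We say that $[\alpha]$ is \emph{$K$-positive for $\chi$} if it contains a smooth form whose eigenvalues with respect to $\chi$ lie in $K$ at every point. Admissibility is a condition of this kind. So is the existence of a strict subsolution, or of a $\mathcal C$-subsolution, of an equation with constant right-hand side.

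Let $K_p\subset\R^p$ be the projection of $K$ to the first $p$ coordinates. Write $\one=(1,\ldots,1)$, and define the \emph{thresholds}
\begin{equation}\label{eq:thresholds}
r_j=\inf\{t:t\one\in K_{n-j}\},\qquad 0\le j\le n-1.
\end{equation}
They satisfy $r_0\ge r_1\ge\cdots\ge-\infty$, and $r_0$ is finite. Let $d$ be the number of finite thresholds. The \emph{polynomial of $K$} is the Abel-Goncharov polynomial
\begin{equation}\label{eq:poly}
f_K(t)=d!\int_{r_0}^t dt_1\int_{r_1}^{t_1}dt_2\cdots\int_{r_{d-1}}^{t_{d-1}}dt_d.
\end{equation}
It is monic of degree $d$, and $r_j$ is the largest real root of $f_K^{(j)}$. Thus $f_K$ is right-Noetherian.

For $g=\sum g_it^i$ and an irreducible analytic subvariety $V\subset X$ of dimension $p\ge\deg g$, put
\[
I_V(g,\alpha)=\sum_i g_i\int_V\alpha^i\wedge\chi^{p-i}.
\]
For $f$ of degree $d$, we say that $[\alpha]$ satisfies the \emph{strict inequalities} of $f$ if
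\begin{equation}\label{eq:NM}
I_V(f^{(j)},\alpha)>0,\qquad \operatorname{codim}V\le j\le d-1,
\end{equation}
for all $V$, including $X$. The \emph{weak inequalities} are obtained by replacing $>$ with $\ge$.

We call $K$ \emph{tame} if no projection $K_p\ne\R^p$ contains a line parallel to a coordinate axis. Convex elliptic sets are tame, and so are all elliptic sets contained in a translate of the positive orthant.

\begin{theorem}\label{thm:main}
Let $K\subset\R^n$ be an elliptic set.
\begin{enumerate}
\item If $[\alpha]$ satisfies the strict inequalities of $f_K$, then it is $K$-positive for some K\"ahler form $\chi'\in[\chi]$.
\item If $K$ is tame and $[\alpha]$ is $K$-positive for every K\"ahler form $\chi'\in[\chi]$, then it satisfies the weak inequalities of $f_K$.
\end{enumerate}
\end{theorem}

For the cone $\Ccal_f$ of a right-Noetherian polynomial, recalled in Section~\ref{sec:prelim}, the criterion of \cite{FLZZ} holds for each single metric. The next theorem shows that no other tame set has this property. The quantifiers in Theorem~\ref{thm:main} are therefore unavoidable.

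\begin{theorem}\label{thm:rigid}
For a tame elliptic set $K\subset\R^n$, the following are equivalent.
\begin{enumerate}
\item On every compact K\"ahler $n$-fold, $K$-positivity of $[\alpha]$ for $\chi$ depends only on $[\alpha]$ and $[\chi]$.
\item On some flat complex $n$-torus $(X,\chi)$, all K\"ahler forms in $[\chi]$ have the same $K$-positive classes.
\item $K=\Ccal_f$ for a right-Noetherian polynomial $f$.
\end{enumerate}
\end{theorem}

\subsection{Concave equations}

By a \emph{concave operator} we mean a smooth symmetric concave function $F>0$ on an open convex symmetric cone $\Gamma$, with $(0,\infty)^n\subset\Gamma\ne\R^n$, such that
\[
\partial_iF>0,\qquad F\to0\ \text{at }\partial\Gamma,\qquad \lim_{t\to\infty}F(t\lambda)=\sup F\quad(\lambda\in\Gamma).
\]
A form $\omega$ is \emph{admissible} for $\chi'$ if its eigenvalues $\lambda$ with respect to $\chi'$ lie in $\Gamma$. We then write $F(\omega,\chi')=F(\lambda)$. Solutions are understood to be smooth and admissible. For $0<c<\sup F$, let $f_c$ be the polynomial of $K^c=\{\lambda\in\Gamma:F(\lambda)>c\}$.

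\begin{theorem}[Concave equations]\label{thm:concave}
Let $F$ be a concave operator and $0<c<\sup F$.
\begin{enumerate}
\item Suppose that $I_X(f_c,\alpha)=0$ and that \eqref{eq:NM} holds for $f_c$ whenever $j\ge1$. Then for every $\varepsilon>0$ there are a K\"ahler form $\chi'\in[\chi]$ and a constant $c'$ with $|c'-c|<\varepsilon$ such that $F(\omega,\chi')=c'$ has a solution $\omega\in[\alpha]$.
\item Suppose that for every K\"ahler form $\chi'\in[\chi]$ the equation $F(\omega,\chi')=c'$ has a solution $\omega\in[\alpha]$ for some constant $c'\ge c$. Then $[\alpha]$ satisfies the weak inequalities of $f_c$.
\end{enumerate}
\end{theorem}

For example, the operator $(\sum\lambda_i^{-s})^{-1/s}$, $s>0$, has thresholds $r_j=c(n-j)^{1/s}$. For $s=1$ this gives $f_c=t^n-nct^{n-1}$, the polynomial of the $J$-equation.

\subsection{Form-type equations}

Call $F$ \emph{unbounded} if $F(\lambda+te_n)\to\infty$ as $t\to\infty$ for all $\lambda\in\Gamma$. For such $F$ we consider
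\begin{equation}\label{eq:rhs}
F(\omega,\chi')=e^bh,\qquad \omega\in[\alpha],\quad b\in\R.
\end{equation}
We say that it is \emph{solvable for $\chi'$} if it has a solution for every smooth $h>0$.

\begin{theorem}\label{thm:cone}
Let $F$ be an unbounded concave operator, and let $k$ be the least integer with $e_1+\cdots+e_k\in\Gamma$. Consider the numbers
\begin{equation}\label{eq:knumbers}
\int_V\alpha^i\wedge\chi^{\dim V-i},\qquad 1\le i\le k-\operatorname{codim}V.
\end{equation}
If they are all positive, then \eqref{eq:rhs} is solvable for some K\"ahler form $\chi'\in[\chi]$. If \eqref{eq:rhs} is solvable for every K\"ahler form $\chi'\in[\chi]$, then they are all nonnegative.
\end{theorem}

For the form-type equations these implications become equivalences.

\begin{corollary}\label{cor:form}
\leavevmode
\begin{enumerate}
\item Let $F$ be the geometric mean of the sums $\lambda_{i_1}+\cdots+\lambda_{i_p}$, $i_1<\cdots<i_p$, on the cone where these sums are positive. Then \eqref{eq:rhs} is solvable in $[\alpha]+t[\chi]$ for all $t>0$ and all K\"ahler forms $\chi'\in[\chi]$ if and only if the numbers \eqref{eq:knumbers} with $k=n-p+1$ are nonnegative.
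\item Let $1\le m<n$ and $F=\sigma_m(\mu)^{1/m}$, where $\mu_i=\sum_{j\ne i}\lambda_j$ and $\mu$ lies in the G\aa rding cone of $\sigma_m$. Then \eqref{eq:rhs} is solvable for some K\"ahler form $\chi'\in[\chi]$ if and only if $\int_X\alpha\wedge\chi^{n-1}>0$.
\end{enumerate}
\end{corollary}

The case $p=n-1$ of (i) is the equation of \cite{FWW,TW}. Its numbers are $\int_X\alpha^2\chi^{n-2}$, $\int_X\alpha\chi^{n-1}$, and $\int_D\alpha\chi^{n-2}$ for prime divisors $D$.

\subsection{Outline of the proof}

We let the potentials of $\alpha$ and $\chi$ oscillate together. An oscillation in one real direction moves the pair $(\alpha,\chi)$ along a rank-one segment. In Section~\ref{sec:hull} we show that every point of $\Ccal_{f_K}$ splits along such segments into points of $K$. For tame $K$, every point outside $\overline{\Ccal_{f_K}}$ likewise splits into points outside $\overline K$. This is how the polynomial arises.

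Section~\ref{sec:ci} realizes these splittings by smooth forms. The oscillations are those of convex integration, as developed by Gromov \cite{Gro} and by M\"uller and \v Sver\'ak \cite{MS}. They give the desired condition only away from thin walls. Along each wall we crease an auxiliary potential, which gains one large eigenvalue at almost no cost. Creases on null sets also appear, for another purpose, in Tosatti's work \cite{Tos}. We repeat the construction inside the walls with transverse new walls. After $n$ rounds the auxiliary form is large in all directions on the remaining set, and adding it gives the condition everywhere. Combined with the polynomial criterion of \cite{FLZZ}, this proves Theorem~\ref{thm:main}(i).

For (ii), the same criterion gives a subvariety on which an intersection number vanishes. Section~\ref{sec:super} constructs a bounded smooth supersolution on its regular part. Convex integration turns this into a supersolution for $K$, and the maximum principle then excludes $K$-positivity. Section~\ref{sec:proof} carries this out and proves Theorem~\ref{thm:rigid}. Section~\ref{sec:pde} treats the equations, and Section~\ref{sec:ex} gives examples.

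\section{Preliminary}\label{sec:prelim}

We identify real $(1,1)$-forms at a point with Hermitian forms. The \emph{spectrum} of a pair $(A,B)$ with $B>0$ is the vector of eigenvalues of $A$ with respect to $B$. A pair is said to lie in a symmetric subset of $\R^n$ if its spectrum does. We omit $B$ when it is $\chi$ or a restriction of $\chi$.

\subsection{Polynomial cones}

A real polynomial $g$ of degree $e\ge1$ with positive leading coefficient is \emph{right-Noetherian} if the largest real roots of its derivatives exist and satisfy $r(g)\ge r(g')\ge\cdots\ge r(g^{(e-1)})$. For $n\ge e$, let $P_g$ be the symmetric multi-affine polynomial on $\R^n$ with $P_g(t\one)=g(t)$. Let $\Ccal_g$ be the component of $\{P_g>0\}$ that contains $t\one$ for large $t$. The number of variables will be clear from the context. With $p=\dim V$ variables, we have $I_V(g,\alpha)=\int_VP_g(\alpha)\chi^p$.

The following facts are due to Lin and to Fang and Ma; see \cite[Section 2]{FLZZ} and \cite[Section 2]{FM2}.

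\begin{lemma}\label{lem:cone}
The set $\Ccal_g$ is elliptic, and the Hermitian matrices with spectrum in $\Ccal_g$ form a convex set. A point lies in $\Ccal_g$ if and only if $P_g$ and all its nonzero partial derivatives of every order are positive there. If $p>n-e$, the restriction of a pair in $\Ccal_g$ to a $p$-dimensional subspace lies in $\Ccal_{g^{(n-p)}}\subset\R^p$.
\end{lemma}

Since $P_{g'}=\sum_i\partial_iP_g$, we have $\Ccal_g\subset\Ccal_{g'}$ in $\R^n$ when $e\ge2$. The lemma and averaging over permutations also give
\begin{equation}\label{eq:conefacts}
\Ccal_{g-s}=\Ccal_g\cap\{P_g>s\}\quad(s\ge0),\qquad
\Ccal_g\subset\Big\{\sum\lambda_i>n\,r(g)\Big\}.
\end{equation}

\begin{theorem}[{\cite[Theorem 7.2]{FLZZ}}]\label{thm:FLZZ}
Let $f$ be right-Noetherian of degree $1\le d\le n$. Then $[\alpha]$ is $\Ccal_f$-positive for $\chi$ if and only if it satisfies the strict inequalities of $f$.
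\end{theorem}

Sufficiency is the cited theorem with auxiliary K\"ahler form $\chi$. Necessity follows from Lemma~\ref{lem:cone}. By Taylor's formula, $[\alpha]$ satisfies the weak inequalities if and only if $[\alpha]+t[\chi]$ satisfies the strict ones for all $t>0$.

\subsection{Elliptic sets}

Let $K$ be elliptic, and put $K^-=\R^n\setminus\overline K$. We have $\overline K+(0,\infty)^n\subset K$, and $K^-$ is stable under lowering coordinates. By eigenvalue interlacing, the restriction of a pair in $K$ to a $p$-dimensional subspace lies in $K_p$.

If $p\le n-d$, then $K_p=\R^p$. If $p>n-d$, then $K_p$ is elliptic with thresholds $r_{n-p},\ldots,r_{n-1}$, so its polynomial is a positive multiple of $f_K^{(n-p)}$. It is tame if $K$ is. For convex $K$, averaging over permutations gives
\begin{equation}\label{eq:mean}
K_{n-j}\subset\{\mu:\mu_1+\cdots+\mu_{n-j}>(n-j)r_j\},
\end{equation}
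which shows that $K$ is tame.

If $K$ is tame, then for every $M$ some point $(t,M,\ldots,M)$ is outside $K$. Hence $N=K^-$ has the following property:
\begin{equation}\label{eq:tame}
\text{for each $M$ there is $\Lambda$ such that }\{\max\lambda_i\le M,\ \min\lambda_i\le-\Lambda\}\subset N.
\end{equation}

\subsection{Potentials}

For a proper analytic set $Z\subset X$, we patch the squared norms of local generators of its ideal as in \cite[Lemma 2.1]{DP}. This gives a smooth function $0\le q_Z\le1$ with zero set $Z$ such that
\[
\ddc\log(q_Z+\varepsilon)\ge-C\chi
\]
uniformly in $\varepsilon\ge0$. At points of $Z$ we have $dq_Z=0$ and $\ddc q_Z\ge0$. At regular points of $Z$, the kernel of $\ddc q_Z$ is $TZ$.

We use the regularized maximum $M_\eta$ of \cite[Chapter I, Lemma 5.18]{Dem}. It satisfies $\max\le M_\eta\le\max+\eta$. An argument that is at least $2\eta$ below the largest one can be omitted. Moreover, $\ddc M_\eta(v_1,\ldots,v_N)$ dominates a convex combination of the forms $\ddc v_i$ of the remaining arguments.

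\section{Rank-one hulls}\label{sec:hull}

A \emph{tuple} is a list $J=(A_1,\ldots,A_m,B)$ of Hermitian forms on $\mathbb C^n$ with $B>0$. For a covector $\xi$, write $\xi\bar\xi$ for the form $\mathrm i\xi\wedge\bar\xi$. A \emph{rank-one segment} is a segment of tuples with direction $(a_1,\ldots,a_m,b)\,\xi\bar\xi$, where $a_i,b\in\R$.

Let $R$ be an open $GL_n(\mathbb C)$-invariant set of tuples. Let $R^{(1)}\supset R$ be the union of the rank-one segments with both endpoints in $R$, and put
\[
R^{(k+1)}=(R^{(k)})^{(1)},\qquad \widehat R=\bigcup_kR^{(k)}.
\]
These sets are invariant. They are open, because segments can be translated. A rank-one segment with endpoints in $\widehat R$ lies in $\widehat R$. We call $R$ \emph{monotone} if it is stable under adding semipositive forms to the $A_i$. This property passes to $R^{(k)}$ and $\widehat R$. When $m=1$, we identify invariant sets with symmetric subsets of $\R^n$.

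\subsection{Splitting two eigenvalues}

\begin{lemma}\label{lem:split}
Let $(A,B)$ have spectrum $(\nu,x,y)$, where $\nu\in\R^{n-2}$. Let $x<\rho<y$, put $c=x+y-\rho$, and let $a\ne c$. Then there is a rank-one half-line $(A_s,B_s)$, $s>0$, with $(A_1,B_1)=(A,B)$, whose spectrum tends to $(\nu,\rho,a)$ as $s\to\infty$ and to $(\nu,z_a,\pm\infty)$ as $s\to0$. The sign is that of $c-a$, and
\[
z_a=\rho-\frac{(\rho-x)(y-\rho)}{c-a}.
\]
\end{lemma}

\begin{proof}
Keep the block of $\nu$ fixed. On the remaining plane take
\[
A_s=\begin{pmatrix}\rho&\beta\\ \beta&c+a(s-1)\end{pmatrix},\qquad
B_s=\begin{pmatrix}1&0\\0&s\end{pmatrix},\qquad \beta^2=(\rho-x)(y-\rho).
\]
The matrix $A_1$ has trace $x+y$ and determinant $xy$. The characteristic equation is
\[
(\rho-\lambda)\bigl(c-a+s(a-\lambda)\bigr)=\beta^2,
\]
and both limits follow from it.
\end{proof}

\subsection{The hulls of an elliptic set and its complement}

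\begin{proposition}\label{prop:hull}
Let $K\subset\R^n$ be elliptic, with $n\ge1$, and let $f=f_K$. Then $\Ccal_f\subset\widehat K$. If $K$ is tame, then also $\R^n\setminus\overline{\Ccal_f}\subset\widehat{K^-}$.
\end{proposition}

\begin{proof}
In all statements about $K^-$ we assume that $K$ is tame. We use induction on $n$. For $n=1$, both $K$ and $\Ccal_f$ equal $(r_0,\infty)$.

Let $n\ge2$. Put $\Ccal'=\Ccal_{f'}\subset\R^{n-1}$ if $d\ge2$, and $\Ccal'=\R^{n-1}=K_{n-1}$ if $d=1$. We first note two facts.
\begin{enumerate}[label=(\alph*)]
\item If $\mu\in\Ccal'$, there are a neighborhood of $\mu$ and a number $T_0$ such that $(\mu',T)\in\widehat K$ for all $\mu'$ in this neighborhood and all $T\ge T_0$.
\item If $\mu\notin\overline{\Ccal'}$, then $(\mu,T)\in\widehat{K^-}$ for all $T$.
\end{enumerate}
For (a), the induction hypothesis splits $\mu$ into finitely many points $\mu_i\in K_{n-1}$. For large $T$, every $(\mu_i,T)$ lies in $K$. Adding a fixed one-dimensional block to all the segments gives $(\mu,T)\in\widehat K$. Openness and monotonicity of $\widehat K$ then give (a). The proof of (b) is the same, since $\mu_i\notin\overline{K_{n-1}}$ implies $(\mu_i,T)\notin\overline K$ for all $T$.

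Fix $\varepsilon>0$, and put
\[
\Sigma_\varepsilon=\Ccal_f\cap\{P_f=\varepsilon\},\qquad \rho=r(f-\varepsilon)>r_0.
\]
We claim that
\begin{equation}\label{eq:claim}
\lambda\in\widehat K\quad\text{and}\quad\lambda-t\one\in\widehat{K^-}
\qquad\text{for }\lambda\in\Sigma_\varepsilon,\ t>\rho-r_0.
\end{equation}
We prove this by induction on the number of entries of $\lambda$ different from $\rho$. For $\lambda=\rho\one$ it follows from the definition of $r_0$. Now let $\lambda\ne\rho\one$. Since $P_f$ is strictly increasing in each variable on $\Ccal_f$ and $\rho\one\in\Sigma_\varepsilon$, we can write $\lambda=(\nu,x,y)$ with $x<\rho<y$. We use the notation of Lemma~\ref{lem:split}.

Suppose that $d\ge2$. By symmetry and Lemma~\ref{lem:cone},
\[
P_f(\nu,x',y')=Q\,(x'-z)(y'-z)+Q',\qquad Q>0,\quad z<x,
\]
where $Q,Q',z$ depend only on $\nu$. The polarization of $f'$ in $n-1$ variables is $n\partial_nP_f$, and its value at $(\nu,x')$ is $nQ(x'-z)$. Since $(\nu,x)\in\Ccal'$, it follows that $(\nu,x')\in\Ccal'$ exactly when $x'>z$.

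Define $a$ by $(\rho-z)(a-z)=(x-z)(y-z)$. An arc of a hyperbola joins $\lambda$ to $(\nu,\rho,a)$ within $\{P_f=\varepsilon\}$, so $(\nu,\rho,a)\in\Sigma_\varepsilon$. This point has fewer entries different from $\rho$, so it satisfies \eqref{eq:claim}. A direct computation gives
\[
c-a=\frac{(\rho-x)(y-\rho)}{\rho-z}>0,\qquad z_a=z.
\]
As $(\nu,z)\notin\Ccal'$, we have $(\nu,z)-t\one\notin\overline{\Ccal'}$. Thus $(A_s-tB_s,B_s)$ lies in $\widehat{K^-}$ for small $s$ by (b), and for large $s$ by openness. Hence $\lambda-t\one\in\widehat{K^-}$.

Next replace $a$ by a slightly smaller number $a'$. Then $(\nu,\rho,a')$ is still in $\widehat K$, and $z_{a'}>z$. By (a), the new half-line lies in $\widehat K$ near both ends. Hence $\lambda\in\widehat K$.

Suppose that $d=1$. Then $(\nu,\rho,c)\in\Sigma_\varepsilon$, and this point satisfies \eqref{eq:claim}. Taking $a$ slightly below $c$ and using (a), we get $\lambda\in\widehat K$. If we take $a$ slightly above $c$, then one eigenvalue tends to $-\infty$ as $s\to0$ and the others stay bounded. By \eqref{eq:tame}, we get $\lambda-t\one\in\widehat{K^-}$. This proves \eqref{eq:claim}.

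Every point of $\Ccal_f$ lies in some $\Sigma_\varepsilon$, which gives the first assertion. If $\lambda\notin\overline{\Ccal_f}$, then $\lambda+t_0\one\in\partial\Ccal_f$ for some $t_0>0$. As $t\downarrow t_0$, the point $\lambda+t\one$ lies in $\Sigma_\varepsilon$ with $\varepsilon\to0$, so $\rho\to r_0$. Eventually $t>\rho-r_0$, and \eqref{eq:claim} gives $\lambda\in\widehat{K^-}$.
\end{proof}

\section{Convex integration}\label{sec:ci}

\begin{theorem}\label{thm:ci}
Let $R$ be a nonempty open invariant monotone set of tuples. Let $J=(\alpha_1,\ldots,\alpha_m,\chi)$ be smooth real $(1,1)$-forms on a complex $n$-manifold $Y$, with $\chi>0$. Suppose that $J\in\widehat R$ everywhere and that $J\in R$ outside a compact set. Then there is $U\in C_c^\infty(Y,\R^{m+1})$ such that $J+\ddc U\in R$ at every point.
\end{theorem}

We fix a Hermitian metric $\chi_0$ on $Y$. In this section, eigenvalues of a single form are taken with respect to $\chi_0$. A field of tuples \emph{takes values in} a set $Z$ if its matrices in all $\chi_0$-unitary frames belong to $Z$.

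\subsection{Creases along walls}

A \emph{wall with conormal $\xi$} is a compact subset of a hyperplane $\{\operatorname{Re}\xi(z)=s\}$ in a holomorphic chart.

\begin{lemma}\label{lem:crease}
Given a wall and $\Lambda,\varepsilon>0$, there is a smooth function $w$, compactly supported in the chart, such that $\ddc w\ge-\varepsilon\chi_0$ everywhere and $\ddc w\ge\Lambda\xi\bar\xi-\varepsilon\chi_0$ near the wall.
\end{lemma}

\begin{proof}
Fix a cutoff $\zeta\ge0$ equal to one near the wall, and put $w=\zeta\,\phi(\operatorname{Re}\xi-s)$. Here $\phi$ is smooth and convex, $\phi(0)=\phi'(0)=0$, and $\phi''=4\Lambda$ near zero. Then
\[
\ddc w=\tfrac14\zeta\phi''\xi\bar\xi+O\Big(\int_\R\phi''\Big),
\]
and the integral can be made arbitrarily small.
\end{proof}

\subsection{Gaining one large eigenvalue}

\begin{lemma}\label{lem:step}
Let $Z\subset R^{(1)}$ be compact and $0\le l<n$. There are a compact set $Z'\subset R^{(1)}$ and $\theta>0$, depending only on $R,Z,l$, with the following property.

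Let $O\subset Y$ be open and $\Lambda>0$. Let $J$ be a smooth field on $O$ with values in $Z$, such that $E=\{J\notin R\}$ is compact. Let $\gamma>0$ be a smooth form on $O$ with at least $l$ eigenvalues greater than $\Lambda$ at each point of $E$. Then there are smooth $U$ and $w$, compactly supported in $O$, such that
\begin{enumerate}
\item $J'=J+\ddc U$ takes values in $Z'$, and $\gamma'=\gamma+\ddc w>0$;
\item wherever $J'\notin R$, the form $\gamma'$ has at least $l+1$ eigenvalues greater than $\theta\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choice of segments.} Let $J_0\in Z$, and let $W$ be an $l$-dimensional complex space of covectors. There are $t_1,t_2>0$, $\mathbf a\in\R^{m+1}$, and a unit covector $\xi$ such that
\[
J_0-t_1\mathbf a\,\xi\bar\xi\in R,\qquad J_0+t_2\mathbf a\,\xi\bar\xi\in R.
\]
If $J_0\in R$, we take $\mathbf a=0$. Since $R$ is open, we can perturb $\xi$ so that $\xi\notin W$. The same data then work for all nearby $(J_0,W)$. By compactness, we can choose the data for all $(J_0,W)$ so that the following hold with one constant $0<\rho\le n^{-1/2}$. The distance from $\xi$ to $W$ is at least $\rho$. The closed $2\rho$-balls about both endpoints lie in $R$. The $2\rho$-neighborhood of the segment lies in a fixed compact set $Z''\subset R^{(1)}$.

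\emph{Choice of cubes.} Let $x\in E$. Let $W$ be spanned by orthonormal eigencovectors $\xi_1,\ldots,\xi_l$ for the $l$ largest eigenvalues of $\gamma(x)$, and put $\pi=\sum\xi_k\bar\xi_k$. Then $\gamma(x)>\Lambda\pi$. Take a unit vector $v$ annihilated by $W$. Choose holomorphic coordinates centered at $x$ and $\chi_0$-unitary there, such that $|dz_k(v)|=n^{-1/2}$ for all $k$. Each $dz_k$ then has distance at least $\rho$ from $W$.

Take the segment chosen above for $(J(x),W)$, and regard it and $\pi$ as constant in these coordinates. Choose an open coordinate cube $Q$ centered at $x$, with $2Q\Subset O$, so small that on $\overline{2Q}$
\[
|J-J(x)|<\rho,\qquad \gamma>\Lambda\pi,\qquad \tfrac12\chi_0(x)\le\chi_0\le2\chi_0(x).
\]
Cover $E$ by finitely many such cubes $Q_1,\ldots,Q_N$, and index their data by $i$. Fix $\varepsilon_0>0$ with $\gamma>\Lambda\pi_i+2\varepsilon_0\chi_0$ on each $\overline{2Q_i}$.

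The faces of $Q_i$ are walls in the chart $2Q_i$, with conormals $dz_k$. Apply Lemma~\ref{lem:crease} to all faces, with errors whose sum is at most $\varepsilon_0$. Let $\Omega_1$ be the union of the resulting open neighborhoods of the faces.

\emph{Oscillation.} The open sets $O_i=Q_i\setminus\bigcup_{j<i}\overline{Q_j}$ are disjoint, and their boundaries lie in $\Omega_1$. Choose $\zeta_i\in C_c^\infty(O_i)$ with $0\le\zeta_i\le1$ and $\zeta_i=1$ on $O_i\setminus\Omega_1$. Let $\phi_i$ be a periodic $C^{1,1}$ function such that $\phi_i''/4$ takes the values $-t_{1,i}$ and $t_{2,i}$, with two jumps in each period. Let $\phi_{i,\tau}$ be its mollification at scale $\tau$, and put
\[
U=\sum_i\zeta_i\,\delta^2\phi_{i,\tau}(\operatorname{Re}\xi_i/\delta)\,\mathbf a_i,
\]
where $\xi_i$ now denotes the covector of the segment of $Q_i$. On $O_i$ we have
\[
\ddc U=\tfrac14\zeta_i\phi_{i,\tau}''\,\mathbf a_i\,\xi_i\bar\xi_i+O(\delta),
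\]
uniformly in $\tau$. Fix $\delta$ so that the error is less than $\rho$.

The jumps of $\phi_i''(\operatorname{Re}\xi_i/\delta)$ meet $\operatorname{supp}\zeta_i$ in finitely many walls with conormal $\xi_i$. Apply Lemma~\ref{lem:crease} to these walls, again with total error at most $\varepsilon_0$. Let $\Omega_2$ be the union of the resulting neighborhoods. Finally, take $\tau$ so small that $\phi_{i,\tau}''=\phi_i''$ at all points of $\operatorname{supp}\zeta_i\setminus\Omega_2$. Let $w$ be the sum of all the functions obtained from Lemma~\ref{lem:crease}.

\emph{Verification.} On $O_i$, the coordinate matrix of $J'$ is within $2\rho$ of the chosen segment, so it lies in $Z''$. The changes of frame to $\chi_0$-unitary frames range over a fixed compact subset of $GL_n(\mathbb C)$. Elsewhere $J'=J$. This gives $Z'$. The choice of $\varepsilon_0$ gives $\gamma'>0$.

On $O_i\setminus(\Omega_1\cup\Omega_2)$, the tuple $J'$ is within $2\rho$ of an endpoint and so lies in $R$. Outside the cubes, $J'=J\in R$. Hence a point with $J'\notin R$ lies in $\Omega_1\cup\Omega_2$. At such a point
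\[
\gamma'\ge\Lambda(\pi_i+\xi\bar\xi)
\]
for some $i$ and some unit covector $\xi$ whose distance $\sin\vartheta$ from $W_i$ is at least $\rho$. The form $\pi_i+\xi\bar\xi$ has rank $l+1$, and its nonzero Euclidean eigenvalues are at least $1-\cos\vartheta\ge\rho^2/2$. Thus (ii) holds with $\theta=\rho^2/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
By compactness, $J\in R^{(k)}$ everywhere for some $k$. It suffices to treat $k=1$, since that case can be applied in turn to $R^{(k-1)},\ldots,R$.

Choose an open set $O\Subset Y$ containing the compact set $\{J\notin R\}$. For small $\delta>0$, the field
\[
J^0=J-\delta(\chi_0,\ldots,\chi_0,0)
\]
on $O$ takes values in a compact subset of $R^{(1)}$, and it lies in $R$ outside a compact subset of $O$. Starting from $J^0$ and $\gamma^0=\delta\chi_0$, apply Lemma~\ref{lem:step} for $l=0,\ldots,n-1$. For $l=0$ the hypothesis on $\gamma^0$ holds with any $\Lambda$.

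We obtain a field $J^n$ with values in a compact set $Z_n$, and a form $\gamma^n>0$ such that $\gamma^n>\theta\Lambda\chi_0$ wherever $J^n\notin R$. Here $Z_n$ and $\theta>0$ do not depend on $\Lambda$.

Since $R$ is nonempty, invariant, and monotone, there is $T$ such that every tuple with $A_i\ge TB$ for all $i$ lies in $R$. Hence, for large $\Lambda$, the field $J^n+(\gamma^n,\ldots,\gamma^n,0)$ lies in $R$ wherever $J^n\notin R$. At the other points it lies in $R$ by monotonicity. The terms $\delta\chi_0$ cancel, so this field is $J+\ddc U$ with $U$ compactly supported in $O$.
\end{proof}

\section{Supersolutions on singular subvarieties}\label{sec:super}

In this section $V\subset X$ is irreducible of dimension $p\ge1$, with singular set $S$ and regular part $Y$. Forms are restricted to $Y$ unless we say otherwise, and $\Delta v$ is the trace of $\ddc v$ on $(Y,\chi)$. If $S=\varnothing$, all terms attached to $S$ are to be omitted.

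\begin{proposition}\label{prop:super}
Let $g$ be right-Noetherian of degree $1\le e\le p$, with $I_V(g,\alpha)=0$. Suppose that for every $t>0$ the class $[\alpha]+t[\chi]$ contains a smooth form on $X$ whose restriction to $Y$ lies in $\Ccal_g\subset\R^p$. Let $\kappa>0$, and let $N\subset\R^p$ be a symmetric set satisfying \eqref{eq:tame}. Then there is a bounded $\varphi\in C^\infty(Y)$ such that $\alpha+\ddc\varphi$ lies outside $\overline{\Ccal_{g-\kappa}}$ at every point, and lies in $N$ outside a compact subset of $Y$.
\end{proposition}

\subsection{Three auxiliary lemmas}

\begin{lemma}\label{lem:barrier}
There is $C_0$ with the following property. For every $\Lambda$ there are $h\in C^\infty(X)$ and an open neighborhood $\Omega$ of $S$ such that $\ddc h\ge-C_0\chi$ on $X$, and $\ddc h|_Y$ has an eigenvalue greater than $\Lambda$ at each point of $\Omega\cap Y$.
\end{lemma}

\begin{proof}
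Let $S_0=S$, let $S_{i+1}$ be the singular set of $S_i$, and put $h=\sum_i\log(q_{S_i}+\varepsilon_i)$. Every partial sum has complex Hessian at least $-C_0\chi$, whatever the $\varepsilon_i>0$.

Choose the $\varepsilon_i$ starting from the last index. Let $\Omega_i\subset X$ be the open set where the complex Hessian of some term of index at least $i$ has $n-p+1$ eigenvalues greater than $\Lambda+C_0$. Suppose that $S_{i+1}\subset\Omega_{i+1}$. On the compact set $S_i\setminus\Omega_{i+1}$, the complex Hessian of the $i$th term is $\varepsilon_i^{-1}\ddc q_{S_i}$. This is semipositive of rank at least $n-p+1$, so $S_i\subset\Omega_i$ for small $\varepsilon_i$. Take $\Omega=\Omega_0$. The conclusion follows because subspaces of dimensions $n-p+1$ and $p$ meet nontrivially.
\end{proof}

\begin{lemma}\label{lem:meanvalue}
There is $C_V$ such that every bounded $v\in C^\infty(Y)$ with $\Delta v\ge-M$, $M>0$, satisfies
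\[
\sup_Yv\le C_V\Big(\int_Yv_+\chi^p+M\Big).
\]
\end{lemma}

\begin{proof}
Fix $h$ and $\Omega$ from Lemma~\ref{lem:barrier} with $\Delta h\ge2$ on $\Omega\cap Y$. For small $\varepsilon>0$, the function $v+Mh+\varepsilon\log q_S$ attains its maximum on $Y$ and is strictly subharmonic on $\Omega\cap Y$. Letting $\varepsilon\to0$ gives $\sup_Yv\le\sup_{V\setminus\Omega}v+M\operatorname{osc}h$. On the compact set $V\setminus\Omega\subset Y$ we apply the local mean value inequality.
\end{proof}

\begin{lemma}\label{lem:small}
Let $Y_0\subset Y$ be compact and $\delta,M>0$. For every compact $E\subset Y_0$ of sufficiently small volume, there is $w\in C_c^\infty(Y)$ with $\ddc w\ge-\delta\chi$ on $Y$ and $\Delta w\ge M$ on $E$.
\end{lemma}

\begin{proof}
By summing over a finite cover, we may assume that $Y_0$ lies in a small coordinate cube. We regard this cube as a subset of $\R^{2p}/\mathbb Z^{2p}$. If $E$ has Lebesgue measure less than $\eta$, there is a smooth $H>0$ of mean one on this torus with $H\ge1/(2\eta)$ on $E$. Solve
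\[
\det(I+D^2v)=H,\qquad I+D^2v>0,
\]
with $v$ periodic of mean zero. This is Yau's theorem \cite{Yau} on a complex torus, for data independent of the imaginary parts.

Periodicity and $D^2v>-I$ bound $v$ and $\nabla v$ by a dimensional constant. On $E$, the trace of $I+D^2v$ is at least $2p(2\eta)^{-1/(2p)}$. Put $w=\delta'\zeta v$, where $\zeta\ge0$ is a fixed cutoff in the cube equal to one near $Y_0$. Then $\ddc w\ge-C\delta'\chi$ with $C$ independent of $E$. Choose first $\delta'$ and then $\eta$ small.
\end{proof}

\subsection{Construction of the supersolution}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
Call a lower semicontinuous function an \emph{$s$-supersolution} if
\[
\alpha+s\chi+\ddc\zeta\notin\Ccal_{g-\kappa}
\]
at every point where a smooth function $\zeta$ touches it from below. This is the viscosity notion of \cite{CIL}.

\emph{Step 1: a bounded $t$-supersolution.} Put $m_t=I_V(g,\alpha+t\chi)$, and fix $t>0$ with $C_Vm_t<\kappa$. Let $\omega=\alpha+t\chi+\ddc u$ be the form given by the hypothesis. For $\tau>0$, let $\mathcal P$ be the set of $v\in C^\infty(Y)$ that are constant outside a compact set and satisfy
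\begin{equation}\label{eq:perron}
\omega+\ddc v\in\Ccal_g,\qquad P_g(\omega+\ddc v)>\tau v.
\end{equation}
It contains $0$. By \eqref{eq:conefacts}, every $v\in\mathcal P$ satisfies $\Delta v\ge-M$, with $M>0$ independent of $v$ and $\tau$. By Stokes' theorem,
\[
\tau\int_Yv_+\chi^p\le\int_YP_g(\omega+\ddc v)\chi^p=m_t.
\]
Lemma~\ref{lem:meanvalue} gives $\tau v\le C_V(m_t+\tau M)$. Fix $\tau$ so that this bound is less than $\kappa$. Then $v_*=\sup_{v\in\mathcal P}v$ is lower semicontinuous, $v_*\ge0$, and $\tau\sup v_*<\kappa$.

If finitely many functions $v_i$ satisfy \eqref{eq:perron} on an open set, then so does $v=M_\eta(v_1,v_2,\ldots)-3\eta$. Indeed, at a given point the arguments that cannot be omitted satisfy $v_i\ge v$. Their forms $\omega+\ddc v_i$ therefore lie in the convex monotone set $\Ccal_g\cap\{P_g>\tau v\}$.

Suppose that $\zeta$ touches $v_*$ from below at $x$ and that $\omega+\ddc\zeta\in\Ccal_{g-\kappa}$ there. We may assume that the touching is strict and that this inclusion holds on a closed ball $D$ about $x$. For small $\sigma>0$, the function $\zeta+\sigma$ satisfies \eqref{eq:perron} on $D$ and is less than $v_*$ on $\partial D$. By compactness of $\partial D$ and the previous paragraph, some $v\in\mathcal P$ exceeds $\zeta+\sigma$ on $\partial D$. For small $\eta$, the function equal to $M_\eta(v,\zeta+\sigma)-3\eta$ on $D$ and to $v-3\eta$ elsewhere belongs to $\mathcal P$. Its value at $x$ exceeds $v_*(x)$, a contradiction. Thus $\varphi_0=u+v_*$ is a bounded $t$-supersolution.

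\emph{Step 2: choices near $S$.} By Lemma~\ref{lem:barrier}, \eqref{eq:conefacts}, and \eqref{eq:tame}, we can choose $h$ and $\Omega$ such that
\begin{equation}\label{eq:nearS}
\alpha+t\chi-\ddc h\notin\Ccal_g,\qquad \alpha-\ddc h\in N\qquad\text{on }\Omega\cap Y.
\end{equation}
Let $\psi$ be a small positive multiple of $\log q_S$, with $\ddc\psi\ge-t\chi/4$. After subtracting a constant from $h$, we have $-h>\sup\varphi_0-\psi+1$ on $V\setminus\Omega$. Since $\psi\to-\infty$ at $S$, there is an open set $Y_1\Subset Y$ such that $-h<\inf\varphi_0-\psi-1$ on $Y\setminus Y_1$. In particular, $Y\setminus Y_1\subset\Omega$.

\emph{Step 3: a semiconcave supersolution.} Let $\mathsf D$ be the squared Riemannian distance of $(Y,\chi)$. Near $\overline{Y_1}$, put
\[
\varphi_1(x)=\inf_{y\in Y}\bigl\{\varphi_0(y)+\eta\log\bigl(1+\mathsf D(x,y)/\varepsilon\bigr)\bigr\}.
\]
Then $\inf\varphi_0\le\varphi_1\le\sup\varphi_0$. Only points with $\mathsf D(x,y)\le\varepsilon e^{\operatorname{osc}\varphi_0/\eta}$ matter. For fixed $\eta$ and small $\varepsilon$, these lie in a fixed compact set and $\mathsf D$ is smooth there. So the infimum is attained and $\varphi_1$ is locally semiconcave.

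Let $\zeta$ touch $\varphi_1$ from below at $x$, and let $y$ attain the infimum. As in \cite{AFS}, we compare the two points by the parallel transport $\Pi$ along the short geodesic. It is unitary because $\chi$ is K\"ahler. The second variation of energy along a parallel field gives
\[
\operatorname{Hess}\mathsf D\bigl((v,\Pi v),(v,\Pi v)\bigr)\le C\,\mathsf D(x,y)|v|^2,
\]
where $C$ depends only on the curvature near $\overline{Y_1}$. Choose a local biholomorphism $\Phi$ with $\Phi(x)=y$ and $d\Phi_x=\Pi$. On the K\"ahler manifold $Y\times Y$, the complex Hessian is the $(1,1)$-part of the Riemannian Hessian, and it commutes with holomorphic pullback. By concavity of the logarithm, the function
\[
\ell(z)=\eta\log\bigl(1+\mathsf D(z,\Phi(z))/\varepsilon\bigr)
\]
therefore satisfies $\ddc\ell\le C\eta\chi$ at $x$.

The function $\zeta-\ell$ touches $\varphi_0\circ\Phi$ from below at $x$, and $\Phi^*\chi=\chi$ at $x$. Hence
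\[
\Phi^*\alpha+(t-C\eta)\chi+\ddc\zeta\notin\Ccal_{g-\kappa}\quad\text{at }x.
\]
Choose $\eta$ with $C\eta<t/8$, and then $\varepsilon$ so small that $\Phi^*\alpha\ge\alpha-t\chi/8$ at all such $x$. Then $\varphi_1$ is a $(3t/4)$-supersolution, and $\varphi_1-\psi$ is a $(t/2)$-supersolution.

Put $\varphi_2=\min\{\varphi_1-\psi,-h\}$ on $Y_1$ and $\varphi_2=-h$ on $Y\setminus Y_1$. By Step 2, the minimum equals $-h$ near $\partial Y_1$, and it can equal $-h$ only in $\Omega$. Thus $\varphi_2$ is a locally semiconcave $(t/2)$-supersolution on $Y$. By Alexandrov's theorem it has a second-order expansion almost everywhere. At such points
\begin{equation}\label{eq:ae}
\alpha+\tfrac t4\chi+\ddc\varphi_2\notin\overline{\Ccal_{g-\kappa}}.
\end{equation}

\emph{Step 4: smoothing.} Mollify the compactly supported function $\varphi_2+h$, using a partition of unity. We obtain smooth functions $\varphi^\nu$ equal to $-h$ outside a fixed compact set $Y_0\supset Y_1$. Their Hessians are uniformly bounded above, and they converge to the Hessian of $\varphi_2$ wherever it has a second-order expansion. By \eqref{eq:ae}, the volume of the compact set
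\[
E_\nu=\bigl\{x\in Y_0:\alpha+\tfrac t4\chi+\ddc\varphi^\nu\in\overline{\Ccal_{g-\kappa}}\bigr\}
\]
tends to zero.

Fix $M>0$ such that the trace of $\alpha+\ddc\varphi^\nu$ on $Y_0$ is less than $M+p\,r(g)$ for all $\nu$. For large $\nu$, Lemma~\ref{lem:small} gives $w\in C_c^\infty(Y)$ with $\ddc w\ge-t\chi/4$ and $\Delta w\ge M$ on $E_\nu$. Put $\varphi=\varphi^\nu-w$.

On $E_\nu$, the form $\alpha+\ddc\varphi$ is outside $\overline{\Ccal_g}$ by \eqref{eq:conefacts}. Elsewhere it is at most $\alpha+t\chi/4+\ddc\varphi^\nu$, which is outside $\overline{\Ccal_{g-\kappa}}$ by the definition of $E_\nu$ and \eqref{eq:nearS}. Finally, $\varphi=-h$ outside a compact subset of $Y$. So $\varphi$ is bounded, and \eqref{eq:nearS} gives the assertion about $N$.
\end{proof}

\section{The numerical criterion and its rigidity}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $f=f_K$.

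(i) Theorem~\ref{thm:FLZZ} gives $\omega\in[\alpha]$ with $(\omega,\chi)\in\Ccal_f$. By Proposition~\ref{prop:hull}, this pair lies in $\widehat K$. Theorem~\ref{thm:ci} on $Y=X$ gives functions $u,b$ with $\chi+\ddc b>0$ and $(\omega+\ddc u,\chi+\ddc b)\in K$.

(ii) The numbers $t$ for which $[\alpha]+t[\chi]$ is $\Ccal_f$-positive form an open ray $(t_*,\infty)$. If $t_*\le0$, the weak inequalities follow. Suppose that $t_*>0$, and put $\beta=\alpha+t_*\chi$. By Theorem~\ref{thm:FLZZ}, $[\beta]$ satisfies the weak inequalities but not the strict ones. So there are $V$ of dimension $p$ and $n-p\le j\le d-1$ with $I_V(f^{(j)},\beta)=0$. Let $Y$ and $S$ be the regular part and the singular set of $V$. We construct a metric for which $[\alpha]$ is not $K$-positive.

Let $g$ be the monic multiple of $f^{(j)}$, and let $e=d-j$ be its degree. In $\R^p$ we have $\Ccal_{f^{(n-p)}}\subset\Ccal_g$. By Lemma~\ref{lem:cone}, Proposition~\ref{prop:super} therefore applies to $\beta$ and $g$. We use it with $\kappa=t_*^e$ and $N=\R^p\setminus\overline{K_p}$, and obtain a bounded function $\varphi$. Taylor's formula gives $\Ccal_g+t_*\one\subset\Ccal_{g-\kappa}$. Hence $\alpha+\ddc\varphi$ lies outside $\overline{\Ccal_g}$, and thus outside $\overline{\Ccal_{f^{(n-p)}}}$.

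By Proposition~\ref{prop:hull} for the tame set $K_p$, the pair $(\alpha+\ddc\varphi,\chi)$ lies in $\widehat N$ on $Y$. It lies in $N$ outside a compact set, because $\alpha\le\beta$. The set of pairs $(-A,B)$ with $(A,B)\in N$ is monotone. Theorem~\ref{thm:ci} now gives a bounded $\varphi'\in C^\infty(Y)$ and $b\in C_c^\infty(Y)$ such that
\begin{equation}\label{eq:obstruction}
\chi+\ddc b>0,\qquad(\alpha+\ddc\varphi',\chi+\ddc b)\notin K_p\qquad\text{at every point of }Y.
\end{equation}

If $V=X$, put $\chi'=\chi+\ddc b$. Otherwise we extend the metric by the usual gluing; see \cite{DP,CGZ}. Extend $b$ to a smooth function on $X$ that vanishes near $S$. For large $M$, the form $\chi+\ddc(b+Mq_V)$ is positive on $TX$ along $V$, hence on the closure of a neighborhood $O$ of $V$. Choose $\varepsilon>0$ with $\varepsilon\,\ddc\log q_V\ge-\chi/2$. Then choose $C$ with $\varepsilon\log q_V+C>b+Mq_V+2$ on $\partial O$. The function
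\[
\tilde b=\begin{cases}M_1(b+Mq_V,\ \varepsilon\log q_V+C)&\text{on }O,\\ \varepsilon\log q_V+C&\text{on }X\setminus O\end{cases}
\]
is smooth and equals $b+Mq_V$ near $V$. So $\chi'=\chi+\ddc\tilde b$ is K\"ahler, and its restriction to $Y$ is $\chi+\ddc b$.

By hypothesis there is $u\in C^\infty(X)$ with $(\alpha+\ddc u,\chi')\in K$. For small $\delta>0$ we still have $(\alpha+\ddc u-\delta\chi,\chi')\in K$. Let $\psi$ be a positive multiple of $\log q_S$ with $\ddc\psi\ge-\delta\chi$, or let $\psi=0$ if $S=\varnothing$. Since $\varphi'$ is bounded, $u+\psi-\varphi'$ attains its maximum at a point of $Y$. There
\[
(\alpha+\ddc u-\delta\chi)|_Y\le\alpha|_Y+\ddc\varphi'.
\]
The left side lies in $K_p$ with respect to $\chi'|_Y$, so the right side does too. This contradicts \eqref{eq:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Theorem~\ref{thm:FLZZ} shows that (iii) implies (i), and (i) implies (ii).

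On a flat torus, the class of a constant form $\alpha$ is $K$-positive for $\chi$ if and only if $\alpha$ lies in $K$. Indeed, $\alpha\ge\alpha+\ddc u$ at a maximum point of $u$. This holds for every elliptic set.

Assume (ii), and put $f=f_K$. If a constant form lies in $\Ccal_f$, then by Theorem~\ref{thm:main}(i) its class is $K$-positive for some metric in $[\chi]$, hence for $\chi$. Thus $\Ccal_f\subset K$. If a constant form $\alpha$ lies in $K$, its class is $K$-positive for every metric in $[\chi]$. By Theorems~\ref{thm:main}(ii) and~\ref{thm:FLZZ}, $\alpha+t\chi$ lies in $\Ccal_f$ for all $t>0$. As $K$ is open, this gives $K\subset\Ccal_f$.
\end{proof}

\section{The concave equations}\label{sec:pde}

\subsection{Existence from a subsolution and a supersolution}

Fix a K\"ahler form and omit it from the notation. An admissible form with spectrum $\lambda$ is a \emph{$\mathcal C$-subsolution} for a function $h$ if $\lim_{t\to\infty}F(\lambda+te_i)>h$ for all $i$ at every point. Sz\'ekelyhidi \cite[Theorem 2]{Sz} proved that a $\mathcal C$-subsolution gives a $C^{2,a}$ bound for the normalized potential of a cohomologous solution of $F=h>0$. The bound is uniform for compact smooth families of such $h$. The next lemma follows the continuity argument of Guo and Song \cite{GS}. We include the proof because our supersolution need not be admissible.

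\begin{lemma}\label{lem:solve}
Let $\underline\omega\in[\alpha]$ be an admissible $\mathcal C$-subsolution for a smooth function $H\ge F(\underline\omega)$, and let $0<h\le H$ be smooth. Suppose that a smooth form $\overline\omega\in[\alpha]$ satisfies $F(\overline\omega)\le h$ wherever it is admissible. Then $F(\omega)=e^bh$ has a solution $\omega\in[\alpha]$ with $\min(F(\underline\omega)/h)\le e^b\le1$.
\end{lemma}

\begin{proof}
Let $h_s$ move linearly from $F(\underline\omega)$ to $H$, and then from $H$ to $h$. Consider $F(\omega_s)=e^{b_s}h_s$. The linearized operator has index zero. By the maximum principle, its kernel consists of the constants and its range contains no positive function. This gives openness.

On the first part of the path, compare $\omega_s$ with $\underline\omega$ at a maximum point of their relative potential. On the second part, compare it with $\overline\omega$. At that point the comparison form dominates $\omega_s$, so it is admissible and $F(\omega_s)\le h_s$. Thus $b_s\le0$. Comparison with $\underline\omega$ at a minimum point gives $e^{b_s}\ge\min(F(\underline\omega)/h_s)$. Since $e^{b_s}h_s\le H$, the form $\underline\omega$ is a $\mathcal C$-subsolution along the whole path. Sz\'ekelyhidi's estimate and Schauder theory give closedness.
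\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Each projection $\Gamma_{(n-j)}\subset\R^{n-j}$ of $\Gamma$ is an open convex cone containing $\one$. Its threshold $r_j$ is therefore $0$, unless it contains the origin, in which case $r_j=-\infty$. It contains the origin exactly when $j\ge k$. Hence $f_\Gamma=t^k$, whose intersection numbers are positive multiples of \eqref{eq:knumbers}.

Since $F$ is unbounded, an admissible form $\underline\omega$ is a $\mathcal C$-subsolution for every function. After scaling $h$ so that $h\ge F(\underline\omega)$, Lemma~\ref{lem:solve} applies with $H=h$ and $\overline\omega=\underline\omega$. Thus solvability for $\chi'$ is equivalent to $\Gamma$-positivity for $\chi'$, and Theorem~\ref{thm:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:form}]
Both operators are unbounded concave operators. In (i) we have $k=n-p+1$, and Theorem~\ref{thm:cone} gives necessity. The partial derivatives of $\sigma_k$ of order $k-1$ include all sums of $p$ entries, so $\Ccal_{t^k}\subset\Gamma$ by Lemma~\ref{lem:cone}. Theorem~\ref{thm:FLZZ}, applied to each $\chi'$, gives sufficiency.

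In (ii), the vector $\lambda=e_1$ gives $\mu=(0,1,\ldots,1)$. This lies in the G\aa rding cone because $m<n$. So $k=1$, and Theorem~\ref{thm:cone} gives sufficiency. Necessity holds because admissible forms have positive trace.
\end{proof}

\subsection{Two conditions for one metric}

For a general operator we need a subsolution and a supersolution with respect to the same metric. We say that a symmetric set $N\subset\R^n$ \emph{follows the metric} if it has the following property. For every pair $(A,B)\in N$, every $b\in\R$, and every covector $\xi$, there is $a\in\R$ such that $(A+sa\,\xi\bar\xi,B+sb\,\xi\bar\xi)\in N$ whenever the second form is positive.

\begin{lemma}\label{lem:follow}
Every cone $\Ccal_g$ follows the metric. So does every union of sets of the form
\[
\{\lambda:\text{the sum of the $q$ smallest entries of $\lambda$ is less than }c\}.
\]
\end{lemma}

\begin{proof}
We may assume that $\xi\ne0$. Write $A'=A+a\xi\bar\xi$ and $B'=B+b\xi\bar\xi$. For each $x$, the determinant $\det(A'+xB')$ is affine in $(a,b)$, since the perturbation has rank one. Hence
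\[
\det B'\cdot\bigl(P_g(A',B')-P_g(A,B)\bigr)
\]
is a linear function of $(a,b)$. If $(A,B)\in\Ccal_g$, its coefficient of $a$ is positive by Lemma~\ref{lem:cone}. So for given $b$ we can choose $a$ such that $P_g$ is constant along the line. The line then stays in the component $\Ccal_g$.

The sum of the $q$ smallest eigenvalues is the least trace of a restriction to a $q$-dimensional subspace. Fix a subspace that attains it. If $\xi$ vanishes there, take $a=0$. Otherwise the same argument on this subspace keeps the trace constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concave}]
Let $r_j(c)$ be the thresholds of $K^c$. They are nondecreasing in $c$, and they are convex in $c$ because $F$ is concave. So each is either identically $-\infty$ or finite and continuous. Hence $d=\deg f_c$ is constant, and $f_c$ depends continuously on $c$. Part (ii) follows by applying Theorem~\ref{thm:main}(ii) to the convex sets $K^{c-\varepsilon}$ and letting $\varepsilon\to0$.

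We prove (i). Write $f=f_c$. The number $r_0(c)$ is determined by $F(r_0(c)\one)=c$, so it is strictly increasing in $c$. Since $\partial_nF>0$, we have $r_1(c)<r_0(c)$. Fix $c_-\in(c-\varepsilon,c)$, $c_->0$, with $r_0(c_-)>r_1(c)$. For $c_+>c$ close to $c$, put
\[
K^\sharp=\{\lambda\in K^{c_-}:\text{every $n-1$ entries of $\lambda$ form a point of }(K^{c_+})_{n-1}\}.
\]
This is an elliptic set with thresholds $r_0(c_-),r_1(c_+),\ldots,r_{n-1}(c_+)$. As $c_+\downarrow c$, its polynomial $f^\sharp$ tends to the right-Noetherian polynomial $f+\kappa_-$, where $\kappa_-=-f(r_0(c_-))>0$.

By hypothesis, $[\alpha]$ satisfies the strict inequalities of $f+\kappa_-$. Theorem~\ref{thm:FLZZ} gives $\omega_1\in[\alpha]$ lying in $\Ccal_{f+\kappa_-}$. By Lemma~\ref{lem:cone} and compactness, we can fix $c_+<c+\varepsilon$ so that $\omega_1$ lies in $\Ccal_{f^\sharp}$.

Next put $s_0=r_0(c_+)$ and $s_j=r_j(c)$ for $1\le j<d$. Define
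\[
K^\flat=\{\lambda:\text{the sum of the $n-j$ smallest entries exceeds }(n-j)s_j\text{ for }0\le j<d\}.
\]
This is a convex elliptic set, and it contains $K^{c_+}$ by \eqref{eq:mean}. Its finite thresholds are the $s_j$, so its polynomial is $f-\kappa_+$, where $\kappa_+=f(r_0(c_+))>0$. The class $[\alpha]$ satisfies the weak inequalities of $f$, and $I_X(f,\alpha)=0$. Proposition~\ref{prop:super} with $V=X$ therefore gives a smooth $\omega_2\in[\alpha]$ lying outside $\overline{\Ccal_{f-\kappa_+}}$. By Proposition~\ref{prop:hull}, $\omega_2$ lies in $\widehat N$, where $N=(K^\flat)^-$.

Consider the monotone set of triples
\[
R=\{(A_1,A_2,B):(A_1,B)\in K^\sharp,\ (-A_2,B)\in N\}.
\]
We claim that $(\omega_1,-\omega_2,\chi)\in\widehat R$ at every point. First split $(\omega_2,\chi)$ into points of $N$. By Lemma~\ref{lem:follow}, each segment used can be lifted to a segment of triples along which $(A_1,B)$ stays in $\Ccal_{f^\sharp}$. At each resulting triple, split $(A_1,B)$ into points of $K^\sharp$ by Proposition~\ref{prop:hull}. By Lemma~\ref{lem:follow} again, these segments can be lifted so that $(-A_2,B)$ stays in $N$. This proves the claim.

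Theorem~\ref{thm:ci} now gives a K\"ahler form $\chi'\in[\chi]$ and $\underline\omega,\overline\omega\in[\alpha]$ with
\[
(\underline\omega,\chi')\in K^\sharp,\qquad(\overline\omega,\chi')\notin K^{c_+}
\]
at every point. Let $\lambda$ be the spectrum of $(\underline\omega,\chi')$. By compactness, there is $T>0$ such that
\[
\min_iF(\lambda+Te_i)>\max\{F(\lambda),c_+\}\quad\text{on }X.
\]
Choose a smooth function $H$ strictly between the two sides. Lemma~\ref{lem:solve} with $h=c_+$ gives a solution of $F(\omega,\chi')=c'$ with $c_-<c'\le c_+$.
\end{proof}

\section{Examples concerning the choice of metric}\label{sec:ex}

In these examples $(X,\chi)$ is a flat torus and $\alpha$ is constant.

Let $n=3$, and let $\alpha$ have eigenvalues $(-2,3,3)$. All sums of two eigenvalues are positive, so the equation of Corollary~\ref{cor:form}(i) with $p=2$ is solvable for $\chi$. Since $\sigma_2(-2,3,3)=-3$, we have $\int_X\alpha^2\chi<0$. Hence there is a K\"ahler form in $[\chi]$ for which $[\alpha]$ contains no admissible form.

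A change of metric can also create solutions. Let $\alpha$ have eigenvalues $(-3,-3,7)$, and consider Corollary~\ref{cor:form}(ii) with $m=2$. Here $\mu=(4,4,-6)$ and $\sigma_2(\mu)<0$, so $[\alpha]$ contains no admissible form for the flat metric. Since $\alpha$ has positive trace, the equation is solvable for another K\"ahler form in $[\chi]$.

Finally, tameness cannot be dropped from Theorem~\ref{thm:main}(ii). Suppose that $K$ contains the line $\R\times\{T\}^{n-1}$, and let $\alpha$ have eigenvalues $(-M,T+1,\ldots,T+1)$. For every K\"ahler form $\chi'\in[\chi]$, the form
\[
T\chi'+(\alpha-T\chi)\in[\alpha]
\]
has $n-1$ eigenvalues greater than $T$ with respect to $\chi'$, so it lies in $K$. However, $I_X(f_K^{(d-1)},\alpha)<0$ for large $M$. For the LYZ sets $\{\sum\operatorname{arccot}\lambda_i<\Theta\}$, $0<\Theta<n\pi$, such a line exists exactly when $\Theta>\pi$, which is the subcritical range. In the critical and supercritical ranges these sets are tame.

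\begin{thebibliography}{99}
\bibitem{AFS} D. Azagra, J. Ferrera, and B. Sanz, \emph{Viscosity solutions to second order partial differential equations on Riemannian manifolds}, J. Differential Equations 245 (2008).
\bibitem{CNS} L. Caffarelli, L. Nirenberg, and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985).
\bibitem{Chen} G. Chen, \emph{The $J$-equation and the supercritical deformed Hermitian-Yang-Mills equation}, Invent. Math. 225 (2021).
\bibitem{CNX} G. Chen, S. Nie, and Y. Xu, \emph{A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.
\bibitem{CLT} J. Chu, M.-C. Lee, and R. Takahashi, \emph{A Nakai-Moishezon type criterion for supercritical deformed Hermitian-Yang-Mills equation}, arXiv:2105.10725.
\bibitem{CGZ} D. Coman, V. Guedj, and A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).
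\bibitem{CIL} M. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{DaP} V. Datar and V. Pingali, \emph{A numerical criterion for generalised Monge-Amp\`ere equations on projective manifolds}, Geom. Funct. Anal. 31 (2021).
\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem{FM1} H. Fang and B. Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, arXiv:2309.15451.
\bibitem{FM2} H. Fang and B. Ma, \emph{Spectral G\aa rding elliptic equations}, arXiv:2610.15434.
\bibitem{FLZZ} J. Fu, X. Li, D. Zhang, and Z. Zhang, \emph{Nakai-Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.
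\bibitem{FWW} J. Fu, Z. Wang, and D. Wu, \emph{Form-type Calabi-Yau equations}, Math. Res. Lett. 17 (2010).
\bibitem{Gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{GS} B. Guo and J. Song, \emph{Sup-slopes and sub-solutions for fully nonlinear elliptic equations}, arXiv:2405.03074.
\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem on Riemannian manifolds}, J. Differential Geom. 88 (2011).
\bibitem{Lin} C.-M. Lin, \emph{On the convexity of general inverse $\sigma_k$ equations}, J. Funct. Anal. 285 (2023).
\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003).
\bibitem{Song} J. Song, \emph{Nakai-Moishezon criterions for complex Hessian equations}, arXiv:2012.07956.
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).
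\bibitem{Tos} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions on a compact K\"ahler manifold}, J. Amer. Math. Soc. 30 (2017).
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}
\end{document}
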